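\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\surp}{sp}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{New bounds for positive discrepancy and maximum cuts of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The positive discrepancy of a graph is the largest amount by which an induced subgraph exceeds its expected number of edges. We prove that a graph with $n$ vertices, average degree $d\ge1$ and density at most $\frac12-\eps$ has positive discrepancy $\Omega_\eps(d^{1/3}n)$. This is the correct order in the range $d\ge n^{3/4}$ left open by R\"aty, Sudakov and Tomon. We also prove that a graph which is $\eps$-far from every disjoint union of cliques has a cut exceeding half of its edges by $\Omega_\eps(n^{5/4})$. This order is again best possible, and it gives their conjectured bound $\Omega_\eps(n^{1/4})$ for the second eigenvalue of regular graphs far from Tur\'an graphs. Both proofs turn the graph into an approximate two-distance set and solve a relaxed semidefinite program by hand.
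\end{abstract}

\section{Introduction}

Let $G$ be a graph with $n$ vertices, density $p=e(G)/\binom n2$ and average degree $d=p(n-1)$. Its \emph{positive discrepancy} is
\[
\disc^+(G)=\max_{U\subseteq V(G)}\Big(e(G[U])-p\binom{|U|}2\Big).
\]
The question of how small this can be goes back to Erd\H{o}s, Goldberg, Pach and Spencer \cite{egps}. In the language of minimum bisections, Alon \cite{alon} proved that $\disc^+(G)=\Omega(d^{1/2}n)$ for $d$-regular graphs with $d=O(n^{1/9})$. R\"aty, Sudakov and Tomon \cite{rst} treated all $d\le(\frac12-\eps)n$. Their bounds are best possible below $d=n^{3/4}$, and above this point the order remained open. Table \ref{table:known} lists their results next to ours. A restriction on the density is needed, since the balanced complete bipartite graph has positive discrepancy $O(n)$.

\begin{table}[htb]
\caption{Orders of the lower bounds for $\disc^+(G)$}
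\label{table:known}
\begin{tabular}{|c|c|c|}\hline
average degree & bound in \cite{rst} & correct order\\ \hline
$1\le d\le n^{2/3}$ & $d^{1/2}n$ & $d^{1/2}n$\\
$n^{2/3}\le d\le n^{3/4}$ & $n^2/d$ & $n^2/d$\\
$n^{3/4}\le d\le n^{4/5}$ & $n^2/d$ & $d^{1/3}n$ (new)\\
$n^{4/5}\le d\le(\frac12-\eps)n$ & $d^{1/4}n/\log n$ & $d^{1/3}n$ (new)\\ \hline
\end{tabular}
\end{table}

\begin{thm}\label{thm:main}
Let $\eps>0$. If $G$ has $n$ vertices, average degree $d\ge1$ and density $p\le\frac12-\eps$, then
\[
\disc^+(G)\ge\frac{\eps^2}{16000}\,d^{1/3}n .
\]
\end{thm}

Table \ref{table:ex} gives the parameters of regular graphs which attain this order. They are described in Lemma \ref{lem:ex}, and their degrees run from about $n/4$ down to about $n^{3/4}$.

\begin{table}[htb]
\caption{Graphs attaining the order $d^{1/3}n$, where $q=2^m$}
\label{table:ex}
\begin{tabular}{|c|c|c|}\hline
vertices & degree & upper bound for $\disc^+/n$\\ \hline
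$4q^3$ & $q^3-q^2$ & $(q+1)/2$\\
$2^jq^3$, $2\le j\le m$ & $q^3-q^2$ & $(q+1)/2$\\
$q^4$ & $q^3-q^2$ & $(q+1)/2$\\ \hline
\end{tabular}
\end{table}

The \emph{surplus} $\surp(G)$ is the size of a maximum cut minus $e(G)/2$. We call $G$ \emph{$\eps$-far} from a class of graphs if at least $\eps n^2$ edges must be added or deleted to bring it into the class. Disjoint unions of cliques have surplus $O(n)$, and Tur\'an graphs have positive discrepancy $O(n)$. R\"aty, Sudakov and Tomon \cite{rst} conjectured that away from these examples the order jumps to $n^{5/4}$, and the relevant eigenvalue to $n^{1/4}$. The results of Zhang \cite{zha} and of Jin, Milojevi\'c, Tomon and Zhang \cite{jmtz} in this direction lose at least a factor $n^{o(1)}$. We obtain the exact order.

\begin{thm}\label{thm:main1}
For every $\eps>0$ there is $c>0$ with the following properties.
\begin{enumerate}
\item If $G$ is $\eps$-far from the disjoint unions of cliques, then $\surp(G)\ge cn^{5/4}$, and the least adjacency eigenvalue of $G$ is at most $-cn^{1/4}$.
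\item If $G$ is $\eps$-far from the Tur\'an graphs $T(n,r)$, $1\le r\le n$, then $\disc^+(G)\ge cn^{5/4}$. If $G$ is also regular and $n$ is large, then its second eigenvalue is at least $cn^{1/4}$.
\end{enumerate}
\end{thm}

Our method has a parallel in equiangular lines. Yu \cite{yu} kept only three constraints of the Bachoc--Vallentin semidefinite program \cite{bv}, two of them of degrees one and three, and combined them by hand. This is possible because the inner products take only two values. For the angle $\arccos\frac1a$ he obtained a bound of order $a^4$, which is the threshold that reappears in Theorem \ref{thm:main1}. Our proofs also exploit two-valuedness, through different inequalities. The link between equiangular lines and second eigenvalues is due to Balla \cite{bal}. Our account of earlier work on the two questions reflects the literature known to us through 2025.

In Section 2 we construct an approximate two-distance set from a graph and prove Theorem \ref{thm:main}. In Section 3 we apply the same construction to cuts and prove Theorem \ref{thm:main1}. Section 4 contains remarks and open questions.

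\section{New bounds for positive discrepancy}

We write $J$ for the all-one matrix, $\mathbf 1$ for the all-one vector, $\circ$ for the entrywise product, $\langle X,Y\rangle=\sum_{i,j}X_{ij}Y_{ij}$, and $\|X\|_F^2=\langle X,X\rangle$. The notation $X\succeq Y$ means that $X-Y$ is positive semidefinite. By Schur's theorem, $X\circ Y\succeq0$ whenever $X,Y\succeq0$. For a symmetric matrix $B$ with zero diagonal, put
\[
\beta(B)=\max_{x\in[-1,1]^n}x^TBx .
\]
The form $x^TBx$ is affine in each variable, so its maximum over a box is attained at a vertex.

We first recall hyperplane rounding \cite{gw}. Its use with small inner products follows \cite{ckl,rst}.

\begin{lem}\label{lem:round}
If $X\succeq0$ and $X_{ii}\le1$ for all $i$, then
\[
\langle B,X\rangle\le2\beta(B)+0.6\sum_{i,j}|B_{ij}||X_{ij}|^3 .
\]
\end{lem}
\begin{proof}
Raising the diagonal of $X$ to $1$ changes neither side. Let $x$ be the vector of signs of a centered Gaussian vector with covariance $X$. Then $\mathbb E\,x_ix_j=\frac2\pi\arcsin X_{ij}$, so $\sum B_{ij}\arcsin X_{ij}\le\frac\pi2\beta(B)$. Now use $|\arcsin t-t|\le(\frac\pi2-1)|t|^3$ on $[-1,1]$.
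\end{proof}

For a graph $G$ with adjacency matrix $A$ and $0<p<1$, let
\begin{equation}\label{eq:B}
B=A-p(J-I).
\end{equation}
Its off-diagonal entries take the two values $1-p$ and $-p$. Hence $\mathbf 1^TB\mathbf 1=0$ and
\begin{equation}\label{eq:mom}
L:=\sum_{i,j}|B_{ij}|=2(1-p)dn,\qquad \sum_{i,j}B_{ij}^3=\frac{1-2p}2\,L .
\end{equation}

\begin{lem}\label{lem:basic}
Let $B$ be as in \eqref{eq:B}, and let $d_1,\dots,d_n$ be the degrees of $G$. Then
\[
\beta(B)\le8\disc^+(G)\qquad\text{and}\qquad\sum_i|d_i-d|\le2\sqrt{\beta(B)L}.
\]
If $B\preceq\lambda I$, then $\disc^+(G)\le\lambda n/2$. For regular $G$ with second eigenvalue $\lambda_2$, one may take $\lambda=\lambda_2+p$.
\end{lem}
\begin{proof}
We have $2\disc^+(G)=\max_{x\in[0,1]^n}x^TBx$. For $y\in[-1,1]^n$, the values of this form at $(\mathbf 1\pm y)/2$ add up to $y^TBy/2$. This gives the first inequality.

Put $b=\sum|d_i-d|\le L$, $s_i=\sgn(d_i-d)$ and $t=b/L$. Since $(B\mathbf 1)_i=d_i-d$, the value of the form at $(\mathbf 1+ts)/2$ is at least $(2tb-t^2L)/4=b^2/(4L)$. This gives the second inequality.

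The bound by $\lambda n/2$ is immediate. For regular $G$ we have $B\mathbf 1=0$. The largest eigenvalue of $B$ on $\mathbf 1^\perp$ is $\lambda_2+p$, and it is nonnegative because $B$ has trace zero.
\end{proof}

The motivation for our proof is the following calculation. If $B\preceq\lambda I$, then $M=\lambda I-B$ is the Gram matrix of a spherical two-distance set. Keep only the constraint of degree three, $\sum M_{ij}^3\ge0$. By \eqref{eq:mom} it reads
\begin{equation}\label{eq:model}
\lambda^3\ge(1-p)(1-2p)d .
\end{equation}
This recovers the known bound $\lambda_2=\Omega(d^{1/3})$ for regular graphs \cite{bal,ihr,rst}; the short proof in \cite{brst} also rests on Schur's theorem.

Small discrepancy does not imply a small eigenvalue, however, and the usual semidefinite relaxation of $\beta(B)$ loses a logarithm. We therefore put the rounding error of Lemma \ref{lem:round} into the objective function. The dual solution is then a Gram matrix whose entries are close to those of a two-distance set.

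\begin{thm}\label{thm:dual}
Let $B$ be symmetric with zero diagonal. There are $y_1,\dots,y_n\ge0$ and a symmetric matrix $\Phi$ with $|\Phi_{ij}|\le3$ such that
\[
M:=\Diag(y)-B\circ(J-\Phi)\succeq0,
\]
\[
\sum_iy_i\le2\beta(B),\qquad\sum_{i,j}|B_{ij}||\Phi_{ij}|^{3/2}\le26\,\beta(B).
\]
\end{thm}
\begin{proof}
Put $P(X)=\sum|B_{ij}||X_{ij}|^3$, and let $X$ be an optimal solution of
\[
\max\ \langle B,X\rangle-P(X)\qquad\text{subject to}\qquad X\succeq0,\quad X_{ii}=1\ \ (1\le i\le n).
\]
The objective vanishes at $I$. By Lemma \ref{lem:round},
\[
P(X)\le\langle B,X\rangle\le2\beta(B)+0.6P(X),
\]
so $P(X)\le5\beta(B)$.

The gradient of the objective at $X$ is $C=B\circ(J-\Phi)$, where
\[
\Phi_{ij}=3\sgn(B_{ij})\,|X_{ij}|X_{ij}.
\]
Thus $|\Phi_{ij}|\le3$ and $\sum|B_{ij}||\Phi_{ij}|^{3/2}=3^{3/2}P(X)\le26\beta(B)$.

The feasible set is convex, so $X$ also maximizes the linear function $\langle C,\cdot\rangle$ on it. This semidefinite program is strictly feasible. By strong duality there is $y$ with $\Diag(y)\succeq C$ and
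\[
\sum_iy_i=\langle C,X\rangle=\langle B,X\rangle-3P(X)\le2\beta(B).
\]
Finally $y_i\ge C_{ii}=0$.
\end{proof}

By Lemma \ref{lem:basic}, the next statement implies Theorem \ref{thm:main}.

\begin{thm}\label{thm:beta}
If $d\ge1$ and $p\le\frac12-\eps$, then the matrix \eqref{eq:B} satisfies $\beta(B)>c\,d^{1/3}n$ with $c=\eps^2/2000$.
\end{thm}
\begin{proof}
Write $\beta=\beta(B)$ and suppose that $\beta\le cd^{1/3}n$. By \eqref{eq:mom} we have $L\ge dn$ and $\sum B_{ij}^3\ge\eps L$. In particular $\beta\le cL$.

Take $y,\Phi,M$ from Theorem \ref{thm:dual}, and put
\[
T=(2^{14}/\eps)^{1/4}d^{1/3},\qquad U=\{i:y_i\le T\}.
\]
At most $2\beta/T\le2cn$ vertices lie outside $U$. Define $X_{ij}=M_{ij}^2/T^2$ for $i,j\in U$, and $X_{ij}=0$ otherwise. Then $X\succeq0$ by Schur's theorem, $X_{ii}\le1$, and
\[
T^2\langle B,X\rangle=\sum_{i,j\in U}B_{ij}^3(1-\Phi_{ij})^2 .
\]
We compare this sum with $\sum_{i,j}B_{ij}^3$.

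Since $\sum_j|B_{ij}|\le2d+|d_i-d|$, Lemma \ref{lem:basic} gives
\begin{equation}\label{eq:1}
\sum_{(i,j)\notin U\times U}|B_{ij}|^3\le8cdn+4\sqrt{\beta L}\le(8c+4\sqrt c)L .
\end{equation}
Since $|(1-\Phi_{ij})^2-1|\le5|\Phi_{ij}|$, H\"older's inequality gives
\begin{equation}\label{eq:2}
\sum_{i,j}|B_{ij}|^3\,|(1-\Phi_{ij})^2-1|\le5L^{1/3}(26\beta)^{2/3}\le5(26c)^{2/3}L .
\end{equation}
As $\eps\le\frac12$, the right sides of \eqref{eq:1} and \eqref{eq:2} add up to less than $\eps L/2$. Therefore $\langle B,X\rangle\ge\eps L/(2T^2)$.

The off-diagonal entries of $X$ are at most $16/T^2$, and $T^4\ge2^{14}/\eps$. So
\[
\sum_{i,j}|B_{ij}||X_{ij}|^3\le\frac{2^{12}L}{T^6}\le\frac{\eps L}{4T^2}.
\]
Lemma \ref{lem:round} now yields
\[
\beta\ge\frac{\eps L}{8T^2}\ge\frac{\eps^{3/2}}{1024}\,d^{1/3}n>c\,d^{1/3}n,
\]
a contradiction.
\end{proof}

The graphs of Table \ref{table:ex} are quotients of the classical elliptic quadric construction, and are relatives of the graphs obtained from Denniston's arcs \cite{den}. We claim no novelty for them and include the calculation for completeness.

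\begin{lem}\label{lem:ex}
Let $q=2^m$ and $2\le j\le m$. There is a regular graph with $n=2^jq^3$ vertices, degree $q^3-q^2$ and second eigenvalue $q$. Its positive discrepancy is at most $(q+1)n/2$.
\end{lem}
\begin{proof}
Let $N$ and $\Tr$ be the norm and trace from $\F_{q^2}$ to $\F_q$, and let $\chi$ be a nontrivial additive character of $\F_q$. Choose an additive subgroup $V\le\F_q$ of index $2^j$. Take the Cayley graph of $\F_{q^2}\times\F_q\times(\F_q/V)$ with connection set
\[
\{(x,z,N(x)/z+V):x\in\F_{q^2},\ z\in\F_q^*\}.
\]
Its eigenvalues are
\[
\sum_{z\ne0}\sum_x\chi\big(\Tr(a^qx)+bz+cN(x)/z\big),
\]
where $a\in\F_{q^2}$, $b\in\F_q$ and $\chi(cV)=\{1\}$. For $c=0$ and $(a,b)\ne(0,0)$ the sum is $0$ or $-q^2$. For $\gamma\ne0$ we have $\sum_x\chi(\gamma N(x))=1-(q+1)=-q$. Hence for $c\ne0$, completing the square turns the eigenvalue into
\[
-q\sum_{z\ne0}\chi\big((b+N(a)/c)z\big)\in\{q,\,-q(q-1)\},
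\]
and the value $q$ occurs. The last claim follows from Lemma \ref{lem:basic}.
\end{proof}

\section{New bounds for maximum cuts}

The cut defined by $x\in\{\pm1\}^n$ has $e(G)/2-x^TAx/4$ edges. Therefore
\begin{equation}\label{eq:sp}
4\surp(G)=\beta(-A)\le|\lambda_{\min}(A)|\,n .
\end{equation}

We start with what is known. R\"aty, Sudakov and Tomon \cite{rst} proved that regular graphs of density between $\frac12+\eps$ and $1-\eps$ have surplus $\Omega(n^{5/4}/\log n)$. Section 2 already gives the correct order for these graphs.

\begin{cor}\label{cor:reg}
A regular graph $H$ of density between $\frac12+\eps$ and $1-\eps$ has surplus $\Omega_\eps(n^{4/3})$. The exponent is best possible.
\end{cor}
\begin{proof}
Let $B$ be the matrix \eqref{eq:B} of the complement of $H$, so that
\begin{equation}\label{eq:comp}
B=(1-p)(J-I)-A_H .
\end{equation}
Let $x$ attain $\beta(B)$, let $\bar x$ be its mean, and put $x'=(x-\bar x\mathbf 1)/2\in[-1,1]^n$. Since $B\mathbf 1=0$ and $Jx'=0$, we get $-x'^TA_Hx'\ge x'^TBx'=\beta(B)/4$. Now apply Theorem \ref{thm:beta}. For sharpness, apply \eqref{eq:sp} to the complements of the graphs in Lemma \ref{lem:ex} with $j=2$.
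\end{proof}

For arbitrary densities, Zhang \cite{zha} proved that a regular graph far from the Tur\'an graphs has second eigenvalue at least $n^{1/4-o(1)}$. Jin, Milojevi\'c, Tomon and Zhang \cite{jmtz} obtained the analogous bound for the least eigenvalue without regularity, together with results for the surplus. These papers take the entrywise square of the upper part of the spectrum, deduce that $A$ is close to a matrix of low rank, and then find the cliques. We follow this outline. The new ingredients are Theorem \ref{thm:dual} and Lemma \ref{lem:power}, which adds one factor at a time instead of squaring repeatedly.

We will also use the induced removal lemma, in the following special case.

\begin{thm}[\cite{afks}]\label{thm:removal}
A graph with $o(n^3)$ induced paths on three vertices can be turned into a graph with no such path, that is, a disjoint union of cliques, by changing $o(n^2)$ edges.
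\end{thm}

The main step towards Theorem \ref{thm:main1} is the following.

\begin{thm}\label{thm:cliques}
Consider a sequence of graphs $G$ with $n\to\infty$ and $\surp(G)=o(n^{5/4})$. Then $G$ can be turned into a disjoint union of cliques by changing $o(n^2)$ edges.
\end{thm}

We need three lemmas. They concern an $n\times n$ matrix $M$ and numbers $k,\kappa\ge1$ satisfying
\begin{equation}\label{eq:hyp}
M\succeq0,\qquad M_{ii}\le k\ \ (1\le i\le n),\qquad M\circ M\preceq M+\kappa I .
\end{equation}
The model is the Gram matrix $M=A+kI$ of a two-distance set, for which one may take $\kappa=k^2$. For $R\ge1$, let $M_R$ be the part of the spectral decomposition of $M$ with eigenvalues at least $n/R$. Put
\[
s(R)=\frac1n\operatorname{trace}M_R,\qquad Q=\frac n{2\kappa}.
\]
Note that $M_R$ has rank at most $Rs(R)$.

\begin{lem}\label{lem:absorb}
Suppose that $0\preceq Z\preceq M+\kappa I$ and that $Z$ has rank at most $\rho$. Then there are a matrix $Z'$ of rank at most $\rho$ and numbers $e_i\ge0$ with
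\[
0\preceq Z'\preceq M,\qquad Z_{ii}\le2Z'_{ii}+2e_i,\qquad\sum_ie_i\le\kappa\rho .
\]
\end{lem}
\begin{proof}
Write $Z=VV^T$, where $V$ has $\rho$ columns, and put
\[
C_1=M^{1/2}(M+\kappa I)^{-1}V,\qquad C_2=\sqrt\kappa\,(M+\kappa I)^{-1}V .
\]
Then $V=M^{1/2}C_1+\sqrt\kappa\,C_2$ and
\[
C_1^TC_1+C_2^TC_2=V^T(M+\kappa I)^{-1}V\preceq I .
\]
Take $Z'=M^{1/2}C_1C_1^TM^{1/2}$ and $e_i=\kappa(C_2C_2^T)_{ii}$.
\end{proof}

\begin{lem}\label{lem:power}
If $m\ge2$ is an integer and $(8R)^m\le Q$, then $s(R)\le8k^{1/m}$.
\end{lem}
\begin{proof}
Put $Y_1=M_R$, $s=s(R)$ and $\sigma_i=(Y_1)_{ii}$. We may assume $s>0$. Let $r\le Rs$ be the rank of $Y_1$.

We construct matrices $0\preceq Y_j\preceq M$ of rank at most $r^j$. Given $Y_{j-1}$, the matrix $Z=Y_{j-1}\circ Y_1$ has rank at most $r^j$. Moreover
\[
M\circ M-Z=(M-Y_{j-1})\circ M+Y_{j-1}\circ(M-Y_1)\succeq0,
\]
so $0\preceq Z\preceq M+\kappa I$. Lemma \ref{lem:absorb} provides $Y_j$ and numbers $e_{ij}\ge0$ with
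\begin{equation}\label{eq:rec}
(Y_j)_{ii}\ge\tfrac12\sigma_i(Y_{j-1})_{ii}-e_{ij},\qquad\sum_ie_{ij}\le\kappa r^j .
\end{equation}

Call $i$ \emph{heavy} if $\sigma_i\ge s/2$. The sum of $\sigma_i$ over the heavy indices is at least $ns/2$. Call a heavy index \emph{bad at level $j$} if $e_{ij}>(\sigma_i/4)^j$. Such an index has $\sigma_i\le4e_{ij}(8/s)^{j-1}$. So the sum of $\sigma_i$ over the indices bad at level $j$ is at most
\[
4\kappa r^j(8/s)^{j-1}\le\tfrac12\kappa s(8R)^j .
\]
The total over $2\le j\le m$ is less than $\kappa s(8R)^m\le ns/2$. Hence some heavy index $i$ is bad at none of these levels.

For this index, \eqref{eq:rec} and induction give $(Y_j)_{ii}\ge4(\sigma_i/4)^j$ for $1\le j\le m$. Therefore $k\ge M_{ii}\ge(Y_m)_{ii}\ge(s/8)^m$.
\end{proof}

\begin{lem}\label{lem:tail}
Suppose in addition that $k^2\le Q$. For $1\le R\le\sqrt Q/8$ we have $s(R)\le40R^{3/4}$ and
\[
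\|M-M_R\|_F^2\le\Big(430R^{-1/4}+\frac{16k}{\sqrt Q}\Big)n^2 .
\]
\end{lem}
\begin{proof}
Let $m\ge2$ be the largest integer with $(8R)^m\le Q$. Then $k^2<(8R)^{m+1}$, and Lemma \ref{lem:power} gives
\[
s(R)\le8(8R)^{(m+1)/(2m)}\le8(8R)^{3/4}\le40R^{3/4}.
\]
Let $R'$ run through $R,2R,4R,\dots$ as long as $2R'\le\sqrt Q/8$. The squares of the eigenvalues in $[n/(2R'),n/R')$ add up to at most
\[
(n/R')\cdot ns(2R')\le40\cdot2^{3/4}R'^{-1/4}n^2 .
\]
These bounds sum to at most $430R^{-1/4}n^2$. The remaining eigenvalues of $M-M_R$ are less than $16n/\sqrt Q$, and their sum is at most $nk$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cliques}]
Theorem \ref{thm:dual} with $B=-A$ gives
\[
M=\Diag(y)+A\circ(J-\Phi)\succeq0 .
\]
Choose $k\ge1$ with $\surp(G)/n=o(k)$ and $k=o(n^{1/4})$. By \eqref{eq:sp}, all but $o(n)$ vertices satisfy
\[
y_i\le k\qquad\text{and}\qquad\sum_jA_{ij}|\Phi_{ij}|^{3/2}\le k .
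\]
Delete the other vertices, which affects $o(n^2)$ edges. We keep the notation $G,A,M,n$ for what remains.

By H\"older's inequality, $\sum_jA_{ij}|\Phi_{ij}|\le n^{1/3}k^{2/3}$. Put
\[
\kappa=k^2+4n^{1/3}k^{2/3}=o(n^{1/2}).
\]
The diagonal entries of $M\circ M-M$ are at most $k^2$, and its other entries have absolute value at most $4A_{ij}|\Phi_{ij}|$. So \eqref{eq:hyp} holds by Gershgorin's theorem, and $k^2=o(Q)$. Also, each row of $M-A$ has $\ell_1$-norm at most $\kappa$ and entries of size at most $3k$. Hence $\|M-A\|_F=o(n)$.

Fix $\delta>0$. By Lemma \ref{lem:tail} there is a constant $R$ such that $\|M-M_R\|_F\le\delta n$ for large $n$. The matrix $M_R$ is the Gram matrix of vectors $v_i$ in a space of dimension at most $40R^{7/4}$, and the mean of $|v_i|^2$ is at most $40R^{3/4}$. Discard the at most $\delta n$ vertices with $|v_i|^2>40R^{3/4}/\delta$. The other vectors lie in a fixed ball. We can therefore split their vertices into a bounded number of classes so that $v_i\cdot v_j$ varies by at most $\delta$ on each product of two classes. Discard the classes with fewer than $n^{2/3}$ vertices, and let $U$ be the set of remaining vertices.

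Let $W$ be obtained from the principal submatrix $M[U]$ by averaging over each product of two classes. Then $W\succeq0$. Among all matrices which are constant on these products, $W$ is the closest to $M[U]$ in the Frobenius norm. Thus $\|M[U]-W\|_F\le2\delta n$. For large $n$ we get
\[
\|A[U]-W\|_F\le3\delta n,\qquad W_{ii}\le1+\kappa n^{-2/3}\le1.01 .
\]

Let $i,j,l$ be an induced path in $U$ with middle vertex $j$. Since $W\succeq0$,
\[
W_{ii}+W_{jj}+W_{ll}+2W_{il}-2W_{ij}-2W_{jl}\ge0 .
\]
If $W$ differed from $A$ by at most $0.1$ on all three pairs, the left side would be at most $3.03+0.2-3.6<0$. So the path contains a pair on which the difference exceeds $0.1$. There are at most $450\delta^2n^2$ such pairs. Hence $G$ has at most $(450\delta^2+\delta+o(1))n^3$ induced paths on three vertices. As $\delta$ is arbitrary, Theorem \ref{thm:removal} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
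(1) If no $c$ works for the surplus, there is a sequence of $\eps$-far graphs with $\surp(G)/n^{5/4}\to0$. A graph with an edge has surplus at least $\frac12$, so $n\to\infty$. This contradicts Theorem \ref{thm:cliques}. The eigenvalue bound follows from \eqref{eq:sp}.

(2) Suppose that a sequence of $\eps$-far graphs has $\disc^+(G)/n^{5/4}\to0$. These graphs are neither empty nor complete, so a single edge shows that $\disc^+(G)\ge1-p\ge1/\binom n2$. Hence $n\to\infty$.

Let $H$ be the complement of $G$. By \eqref{eq:comp} and Lemma \ref{lem:basic},
\[
4\surp(H)\le\beta(B)+n=o(n^{5/4}).
\]
So $H$ differs in $o(n^2)$ edges from a union of cliques, of sizes $n_1,n_2,\dots$ say. Pass to a subsequence on which the density of $H$ tends to some $\alpha$. The degree bound in Lemma \ref{lem:basic} gives $\sum_tn_t|n_t-\alpha n|=o(n^2)$.

If $\alpha=0$, then $G$ is within $o(n^2)$ edges of $T(n,n)$. Otherwise all but $o(n)$ vertices lie in cliques of size $(\alpha+o(1))n$. Then $\alpha=1/r$ for an integer $r$, and $G$ is within $o(n^2)$ edges of $T(n,r)$. Both cases are contradictions.

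For regular $G$, Lemma \ref{lem:basic} gives $\lambda_2\ge2\disc^+(G)/n-1$.
\end{proof}

The order $n^{5/4}$ is best possible. This is known from de Caen's equiangular lines \cite{cae}, and can also be seen directly as follows.

For $r=4^t$ there are $r/2+1$ mutually unbiased orthonormal bases of $\R^r$ \cite{ccks}. Their $n=r(r/2+1)$ vectors form a tight frame with Gram matrix $I+S/\sqrt r$. Here $S$ vanishes within each basis and has entries $\pm1$ elsewhere. Choose the signs of the vectors so that $\mathbf 1^TS\mathbf 1\le0$; this is possible because random signs give mean zero. Let $K$ be the block diagonal matrix with an all-one block for each basis. Then $A_H=\frac12(S+J+K)-I$ is the adjacency matrix of a graph $H$.

Since $S\succeq-\sqrt r\,I$, we have $\surp(H)=O(n^{5/4})$ by \eqref{eq:sp}. The density of $H$ is at most $\frac12+\frac r{2n}$, and $K\succeq\frac rnJ$. So \eqref{eq:comp} gives $B\preceq(\frac12\sqrt r+1)I$, and the complement of $H$ has positive discrepancy $O(n^{5/4})$.

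Finally, $A_H-\frac12J$ has operator norm $O(n^{3/4})$, so every vertex set of linear size has density $\frac12+o(1)$ in $H$. A union of cliques within $n^2/40$ edges of $H$ would contain a clique on at least $(0.45-o(1))n$ vertices, and that clique alone would need more than $n^2/40$ new edges. Thus $H$ is $\frac1{40}$-far from the unions of cliques for large $n$, and its complement is $\frac1{40}$-far from the Tur\'an graphs.

\section{Discussion and future work}

Theorem \ref{thm:main} has an explicit constant, but we do not expect its dependence on $\eps$ to be optimal. The calculation \eqref{eq:model} suggests the following statement, which we have not proved.

\begin{conj}
There is an absolute constant $c>0$ such that every regular graph of degree $d\ge1$ and density $p<\frac12$ satisfies
\[
\disc^+(G)\ge c\,\big((1-2p)d\big)^{1/3}n .
\]
\end{conj}

The loss in our proof comes from the vertices with large $y_i$. Discarding them changes the sum $\sum B_{ij}^3$, which is small when $p$ is near $\frac12$.

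The constant in Theorem \ref{thm:main1} is not explicit, because we argued with sequences and used the removal lemma. Lemmas \ref{lem:power} and \ref{lem:tail} are quantitative, and it would be interesting to find the best dependence of $c$ on $\eps$.

Now fix a limiting density $p\in(0,1)$. For $p<\frac12$ the positive discrepancy is $\Omega(n^{4/3})$. For $p=1-1/r$ it can be $O(n)$, but only close to a Tur\'an graph. For every other $p>\frac12$ it is $\Omega(n^{5/4})$ by Theorem \ref{thm:main1}. We do not know whether the last order is attained at each such density. The natural way to attain it would be a two-distance set with squared distance ratio $(k-1):k$ and $\Omega(k^4)$ points, in which a prescribed proportion $1-p$ of the pairs are at the shorter distance. The large systems of equiangular lines above give the proportion $\frac12$.

\end{document}
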